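\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\theta}
\newcommand{\s}{\sigma}
\newcommand{\Ld}{\Lambda}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
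\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}

\title[Hyperbolic sine-Gordon model for $\be^2<6\pi$]
{Global dynamics for the two-dimensional hyperbolic sine-Gordon model in the full range $\be^2<6\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sine-Gordon equation on the two-dimensional torus with Gibbsian initial data, both in its Hamiltonian form and with damping and space-time white noise forcing. For every coupling constant and all $0<\be^2<6\pi$, we prove that the renormalized truncated dynamics converge globally in time to a flow preserving the Gibbs measure. This is the whole range below the critical value identified by Zine. It includes the regime $\be^2\ge4\pi$, where the Gibbs measure is singular with respect to the free field.

We pass to coordinates in which the Gibbs measure is Gaussian. In these coordinates a single random operator estimate controls the short-time expansion to all orders. We then prove an abstract criterion, of Nash--Moser type, which turns such expansions into convergence of measure-preserving flows.
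\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The hyperbolic sine-Gordon model}

We consider the following equation on $\T^2=(\R/2\pi\Z)^2$:
\begin{equation}\label{SG}
\dt^2u+\kappa\dt u+(1-\Delta)u+\lambda\sin(\be u)=\sqrt{2\kappa}\,\xi ,
\end{equation}
where $\be>0$, $\lambda\in\R$, $\kappa\ge0$, and $\xi$ is a real space-time white noise. For $\kappa=0$, this is the Hamiltonian massive sine-Gordon equation. For $\kappa>0$, it is the hyperbolic sine-Gordon model, that is, the canonical stochastic quantization of the sine-Gordon field.

Gubinelli, Koch, Oh, and Tolomeo \cite{GKOT} constructed global Gibbs dynamics for the damped equation with a defocusing power nonlinearity. They combined a pathwise local theory, going back to \cite{GKO}, with Bourgain's invariant measure argument \cite{BO96}. This works for every power because Wick powers of the two-dimensional free field lose arbitrarily little regularity. The renormalized sine loses $\be^2/4\pi$ derivatives. Equation \eqref{SG} is therefore the basic two-dimensional test of how singular a wave equation can be while still having Gibbs dynamics.

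Oh, Robert, Sosoe, and Wang \cite{ORSW} carried out the program of \cite{GKOT} for $\be^2<2\pi$. Zine \cite{Zine} extended the range to
\[
\be^2<2\pi\Big(1+\frac{3\sqrt{241}-41}{122}\Big)<2.1\pi ,
\]
and identified $\be^2=6\pi$ as the critical value for the model. At this value the two-point function of the renormalized nonlinearity, which behaves like $(|t|+|x|)^{-\be^2/2\pi}$, ceases to be locally integrable in space-time. In contrast, the parabolic model has a local theory in its whole subcritical range $\be^2<8\pi$; see \cite{HS,CHS}. For related recent work, see \cite{GHOZ} on deterministic data when $\be^2<2\pi$, \cite{FZ} on the sinh-Gordon model, and \cite{BDL} on convergence to equilibrium.

Two obstacles stand in the way of reaching $6\pi$. First, for $\be^2\ge4\pi$ the renormalized nonlinearity has no limit at a fixed time, and the Gibbs measure is singular with respect to the free field; see \cite{HS,GM}. Second, the regularity gained by the Picard iterates tends to zero as $\be^2\to6\pi$, so an expansion of fixed length cannot be expected to cover the range. Our goal in this paper is to construct the dynamics for all $\be^2<6\pi$.

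\subsection{Main result}

Let $\jb n=(1+|n|^2)^{1/2}$, $\Ld=(1-\Delta)^{1/2}$, and $\HH^s=H^s(\T^2)\times H^{s-1}(\T^2)$. Let $\mu_1$ be the centered Gaussian measure with covariance $\Ld^{-2}$, and let $\mu_0$ be the white noise measure. Fix a smooth even function $\chi:\R^2\to[0,1]$, supported in the unit ball and equal to $1$ on the ball of radius $\frac12$. Let $\Pi_N$ be the Fourier multiplier with symbol $\chi(n/N)$, and set
\[
\gamma_N=\exp\Big(\frac{\be^2}{8\pi^2}\sum_{n\in\Z^2}\frac{\chi(n/N)^2}{\jb n^2}\Big)\sim N^{\be^2/4\pi}.
\]
The renormalized truncated equation is
\begin{equation}\label{SGN}
\dt^2u_N+\kappa\dt u_N+(1-\Delta)u_N+\lambda\gamma_N\Pi_N\sin(\be\Pi_Nu_N)=\sqrt{2\kappa}\,\xi .
\end{equation}
It is globally well-posed, and it preserves the truncated Gibbs measure
\[
\vec\rho_N=\rho_N\otimes\mu_0,\qquad
d\rho_N(u)=Z_N^{-1}\exp\Big(\frac{\lambda\gamma_N}{\be}\int_{\T^2}\cos(\be\Pi_Nu)\,dx\Big)d\mu_1(u).
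\]
We write $\vec u=(u,\dt u)$.

\begin{theorem}\label{THM:main}
Let $0<\be^2<6\pi$, $\lambda\in\R$, $\kappa\ge0$, and $\eps>0$. The measures $\vec\rho_N$ converge weakly on $\HH^{-\eps}$ to a probability measure $\vec\rho$. There is a measurable solution map
\[
(\vec u_0,\xi)\longmapsto\mathcal S(\vec u_0,\xi)\in C(\R_+;\HH^{-\eps}),
\]
defined for $\vec\rho\otimes\mathrm{Law}(\xi)$-almost every $(\vec u_0,\xi)$, with the following properties.

\smallskip\noindent
\textup{(i) Convergence.} Let $(\vec u_{0,N})_{N}$ be any sequence of random initial data, independent of $\xi$, such that $\vec u_{0,N}$ has law $\vec\rho_N$ and converges in probability in $\HH^{-\eps}$ to some $\vec u_0$. Such sequences exist. Then, for every $T>0$, the corresponding solutions $\vec u_N$ of \eqref{SGN} converge in probability in $C([0,T];\HH^{-\eps})$ to $\vec u=\mathcal S(\vec u_0,\xi)$.

\smallskip\noindent
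\textup{(ii) Invariance and flow property.} The process $\vec u$ is adapted to the filtration generated by $\vec u_0$ and $\xi$. For each $t\ge0$, the law of $\vec u(t)$ is $\vec\rho$, and almost surely
\[
\vec u(t+\cdot)=\mathcal S\big(\vec u(t),\xi(t+\cdot)\big).
\]

\noindent
\textup{(iii) Independence of the cutoff.} Neither $\vec\rho$ nor $\mathcal S$ depends on $\chi$.
\end{theorem}

Thus the renormalized equation is almost surely globally well-posed with respect to its Gibbs measure, in the sense used in \cite{GKOT}. No counterterm beyond $\gamma_N$ is needed. The existence of $\vec\rho$ is known (see, for example, \cite{BH,GM}) and is recovered along the way.

\subsection{Outline of the proof}

There are three steps.

\smallskip\noindent
{\it Gaussian coordinates.} We use the renormalization flow to transport $\mu_1$ to $\rho_N$. In the new coordinates, the nonlinear part $b$ of the vector field acts on observables by
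\begin{equation}\label{form}
b\cdot Df=D^*(a\,Df).
\end{equation}
Here $D$ is the Malliavin derivative, $D^*$ is its adjoint, and $a$ is a random skew-symmetric operator. The contribution to $a$ from frequency $L$ has operator norm about $L^{\be^2/4\pi-1}$.

\smallskip\noindent
{\it Short times.} Averaging along the linear evolution gains a factor $L^{-1/2}$, which makes these contributions summable when $\be^2<6\pi$. The operators $D$ and $D^*$ cost almost nothing on the functions that occur. Hence \eqref{form} bounds every term of the Dyson series, and no cancellation has to be found by hand. For the equation with cutoff $K$, we conclude that on time intervals of length $K^{-\eps}$ the flow is a polynomial of degree $K^\eps$ in the Gaussian variables, up to an error $K^{-A}$. Here $\eps,A>0$ are arbitrary.

\smallskip\noindent
{\it Long times.} Composing $K^\eps$ such polynomials gives a degree that is far too large. Instead, we pass inductively from the cutoff $K$ to the cutoff $K^{10}$. We join the two flows by a family of measure-preserving flows and expand in the parameter of this family. Invariance of the measure and Markov's inequality for polynomials force the Taylor coefficients to be small. A Newton iteration then supplies the accuracy needed at the next scale. This step is an abstract result (Theorem \ref{THM:abs}) which makes no reference to the wave equation.

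\subsection{Remarks and comments}

(i) We prove nothing for $\be^2\ge6\pi$. Uniqueness in Theorem \ref{THM:main} means uniqueness of the limit of the truncated dynamics; we do not construct a pathwise fixed point depending continuously on an enhanced data set. For $\be^2<4\pi$, the measures $\vec\rho_N$ converge in total variation, so one may take $\vec u_{0,N}=\vec u_0$ with probability tending to one. Our solutions therefore agree with those of \cite{ORSW,Zine} where the latter are defined.

\smallskip\noindent
(ii) Several ingredients are borrowed. The expansion in Lemma \ref{LEM:V} is that of Brydges and Kennedy \cite{BK}, in the form developed for $\be^2<6\pi$ by Bauerschmidt and Bodineau \cite{BB}. The transport is the heat flow map of Kim and Milman \cite{KM}; see \cite{BBD,Shen} for its relation to renormalization. We include proofs adapted to our cutoffs. Vector fields of the form \eqref{form} were studied in \cite{HUZ} as tangent processes. Estimating an antisymmetric generator in place of the nonlinearity is close in spirit to \cite{GP}. Lemma \ref{LEM:poly} is essentially due to Kane \cite{Kane1,Kane2}.

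\smallskip\noindent
(iii) For dispersive equations with polynomial nonlinearities, expansions of arbitrarily high order have been controlled by random tensors and Feynman diagrams \cite{DNY,DH}; see also \cite{BDNY}. Here the identity \eqref{form} takes the place of that analysis.

\section{Preliminary lemmas}\label{SEC:2}

Implicit constants may depend on $\be,\lambda,\kappa,\chi$, the time horizon $T$, and the exponents in a statement. They never depend on $N$.

\subsection{Tools from Gaussian analysis}

Let $H$ be a real separable Hilbert space. We identify $H$ with $\ell^2$ and realize the standard Gaussian vector $g$ over $H$ as the coordinate process on $(\Omega,\PP)$, where $\Omega=\R^\N$. We denote Hilbert and Hilbert--Schmidt norms by $|\cdot|$. In finite dimensions, $D$ is the gradient and $D^*X=x\cdot X-\operatorname{div}X$.

For Hilbert space valued $f$, set $\|f\|_{k,p}=\sum_{r\le k}\|D^rf\|_{L^p(\Omega)}$. Meyer's inequalities \cite{Nu,Shige} state that, for $1<p<\infty$,
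\[
\|f\|_{k,p}\sim\|(1+D^*D)^{k/2}f\|_{L^p},\qquad \|D^*X\|_{k,p}\les\|X\|_{k+1,p}.
\]
Together with the moment inequality for fractional powers of a semigroup generator, they give
\begin{equation}\label{interp}
\|f\|_{1,p}\les\|f\|_{L^p}^{1-1/k}\|f\|_{k,p}^{1/k}.
\end{equation}

Consider a family of functions $f$ depending on $K\ge2$ and possibly on other parameters. We call it {\it tame} if there is a single exponent $C$ such that $\|f\|_{k,p}\le C_{k,p}K^C$ for all $k$ and all finite $p$, uniformly in the parameters. Tameness is preserved by products, by $D$ and $D^*$, and by averaging over a parameter.

For $s\in\R$, we write $f\prec K^s$ if $f$ is tame and $\|f\|_{L^p}\le C_{p,\eps}K^{s+\eps}$ for all finite $p$ and all $\eps>0$. Taking $k$ large in \eqref{interp}, we obtain the following.

\begin{lemma}\label{LEM:tame}
If $f\prec K^s$, then $Df\prec K^s$. If $X\prec K^s$, then $D^*X\prec K^s$.
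\end{lemma}

We also recall Pisier's inequality \cite[Theorem 2.2]{Pi} and the iterated noncommutative Khintchine inequality \cite{HP}. In the latter, we have bounded the Schatten norms by interpolation.

\begin{lemma}\label{LEM:NCK}
Let $2\le p<\infty$.

\noindent\textup{(i)} Let $Z,Z'$ be independent copies of a centered Gaussian vector in a separable Banach space. Let $F$ be a $C^1$ map with bounded derivative and values in a Banach space. Then
\[
\|F(Z)-\E F(Z)\|_{L^p}\le\tfrac\pi2\|DF(Z)Z'\|_{L^p}.
\]

\noindent\textup{(ii)} Let $g_1,\dots,g_k$ be independent standard Gaussian vectors over $H_1,\dots,H_k$. Let $h$ belong to the Hilbert tensor product $\mathcal K\otimes\mathcal K'\otimes H_1\otimes\dots\otimes H_k$, so that $h(g_1,\dots,g_k)$ is a random operator from $\mathcal K'$ to $\mathcal K$. For $S\subset\{1,\dots,k\}$, let $h_S$ denote $h$ viewed as an operator from $\mathcal K'\otimes\bigotimes_{i\notin S}H_i$ to $\mathcal K\otimes\bigotimes_{i\in S}H_i$. Then
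\[
\big\|\|h(g_1,\dots,g_k)\|_\op\big\|_{L^p}\le C_{k,p}\,|h|^{2/p}\max_S\|h_S\|_\op^{1-2/p}.
\]
\end{lemma}

\subsection{Polynomials}

A {\it polynomial} on $\Omega$ is a polynomial in finitely many coordinates with values in a finite-dimensional Hilbert space. A {\it polynomial map} is a map $\Id+f:\Omega\to\Omega$, where $f$ is a polynomial with values in the span of finitely many basis vectors. The following estimates do not depend on any of these dimensions.

\begin{lemma}\label{LEM:poly}
Let $f$ be a polynomial of degree at most $d$.

\noindent\textup{(i)} Let $R\ge1$. Outside an event of probability $O(d^3/R)$, we have $|D^kf(g)|\le R^k|f(g)|$ for all $k$.

\noindent\textup{(ii)} If $f$ is real-valued and $B\ge1$, there is a polynomial $h$ of degree at most $B$ with $\|h\|_{L^2}\le1$ and
\[
\|h-\ind_{\{f\le0\}}\|_{L^2}^2\les dB^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $g'$ be an independent copy of $g$, and set $g_\eta=g\cos\eta+g'\sin\eta$. The law of $(g_\eta,\partial_\eta g_\eta)$ does not depend on $\eta$.

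(i) We may assume that $R\ge2d$. Let $\zeta$ be an independent standard Gaussian vector in the target space of $f$. Then
\[
\psi(\eta):=\jb{\zeta,f(g_\eta)}=e^{-id\eta}q(e^{i\eta})
\]
with $\deg q\le2d$. If $e^{i\eta}$ has distance at least $4d/R$ from the roots of $q$, then $|\psi'(\eta)|\le R|\psi(\eta)|$. Averaging in $\eta$ gives
\[
\PP\big(|\jb{\zeta,Df(g)g'}|>R|\jb{\zeta,f(g)}|\big)\les d^2/R .
\]
Now condition on $g$. By the Paley--Zygmund and Chebyshev inequalities, the bounds $|\jb{\zeta,Df(g)g'}|\gtrsim|Df(g)|$ and $|\jb{\zeta,f(g)}|\les|f(g)|$ hold together with probability bounded below. Hence $\PP(|Df|>R|f|)\les d^2/R$. Apply this to $f,Df,\dots,D^{d-1}f$.

(ii) Let $F=\ind_{\{f\le0\}}$, with chaos expansion $\sum_kF_k$. The function $\eta\mapsto F(g_\eta)$ has at most $2d$ discontinuities on the circle. Therefore
\[
2\sum_k(1-\cos^k\eta)\|F_k\|_{L^2}^2=\PP\big(F(g)\ne F(g_\eta)\big)\le d\eta/\pi .
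\]
Take $\eta=B^{-1/2}$ and $h=\sum_{k\le B}F_k$.
\end{proof}

Finally, let $q$ be a vector-valued polynomial in one variable, of degree at most $B\in\N$. Suppose that $|q|\le M$ at the $B+1$ Chebyshev nodes of $[0,\Theta]$. Lagrange interpolation and A.~Markov's inequality give
\begin{equation}\label{Markov}
\sup_{[0,\Theta]}|q^{(k)}|\le CBM\,(2B^2/\Theta)^k,\qquad k\ge0 .
\end{equation}

\section{A convergence criterion for measure-preserving flows}\label{SEC:3}

\subsection{Statement}

Fix $T\in\N$, $0<\dl\le1$, and $C_0\ge1$. A {\it flow} is a family of $\PP$-preserving maps $\Phi_{t,s}:\Omega\to\Omega$, indexed by $s,t\in[0,T]$, such that almost surely
\[
\Phi_{t,t}=\Id,\qquad \Phi_{t,s}\circ\Phi_{s,r}=\Phi_{t,r},\qquad \Phi_{t,s}(g)-g\in H.
\]
Set
\[
K_j=2^{10^j},\qquad c=\frac\dl{100},\qquad \s_0=\frac c{100},\qquad
\TT_j=[0,T]\cap2^{-\lceil\s_010^j\rceil}\Z .
\]
The grids $\TT_j$ are nested, and $\TT_j$ has mesh comparable to $K_j^{-\s_0}$.

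\begin{theorem}\label{THM:abs}
Let $(\Phi^j)_{j\ge0}$ be flows. Suppose that, for each $j$, there are flows $\phi^\ta$, $0\le\ta\le K_j^\dl$, with $\phi^0=\Phi^j$ and $\phi^1=\Phi^{j+1}$, satisfying the following conditions.

\smallskip\noindent
\textup{(H1)} For all $s,t,\ta$, we have $\|\phi^\ta_{t,s}-\Id\|_{L^2(\Omega;H)}\le K_j^{C_0}$.

\smallskip\noindent
\textup{(H2)} For all $\eps,A>0$, there is $j(\eps,A)$ with the following property. If $j\ge j(\eps,A)$ and $|t-s|\le K_j^{-\eps}$, there are polynomial maps $\hat\phi^\ta_{t,s}$, jointly polynomial in $(\ta,g)$ of degree at most $K_j^\eps$, such that
\[
\sup_{0\le\ta\le K_j^\dl}\|\phi^\ta_{t,s}-\hat\phi^\ta_{t,s}\|_{L^2(\Omega;H)}\le K_j^{-A}.
\]

Then, for every $\eta>0$, there are $j_*$ and an event $G$ with $\PP(G)\ge1-\eta$ such that
\begin{equation}\label{abs}
\PP\Big(G\cap\Big\{\max_{t\in\TT_j}\big|\jb{e,\Phi^{j+1}_{t,0}-\Phi^j_{t,0}}\big|>K_j^{-c/4}\Big\}\Big)\le K_j^{-c/2}
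\end{equation}
for all $j\ge j_*$ and all unit vectors $e\in H$. The index $j_*$ depends only on $\eta,T,\dl,C_0$, and the function $j(\cdot,\cdot)$.
\end{theorem}

\subsection{Polynomial approximations}\label{SUBSEC:conv}

Throughout this section $j$ is large, and we write $K=K_j$ and $\Phi=\Phi^j$. An exponent $O(1)$ is bounded in terms of $C_0$ alone. We use (H2) only when $|t-s|\le K^{-\s_0/10}$. We may therefore assume that $\hat\phi$ has degree $K^{o(1)}$, and that its error is smaller than any fixed power of $K^{-1}$ that we need.

We call an event {\it negligible} if it has probability $O(K^{-1})$. Each argument below involves at most $K$ pairs consisting of a map and a random point $x$ with law $\PP$. All polynomials involved have degree at most $K$. We apply Chebyshev's inequality, and Lemma \ref{LEM:poly}\,(i) with $R=K^{10}$. After discarding a negligible event, we may assume that, for all these pairs,
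\begin{equation}\label{conv1}
|\phi^\ta_{t,s}(x)-x|\le K^{C_0+2},\qquad|\phi^\ta_{t,s}(x)-\hat\phi^\ta_{t,s}(x)|\le K^{-A_*},
\end{equation}
where $A_*$ is as large as we like. By Taylor's formula, we may also assume that the polynomials $f$ satisfy
\begin{equation}\label{conv2}
|f(x+h)-f(x)|\le2K^{10}|h||f(x)|,\qquad|D^kf(x+h)|\le2K^{10k}|f(x)|
\end{equation}
for all $|h|\le K^{-11}$ and all $k$.

In particular, suppose that a polynomial map moves some point of the ball $\{x+h:|h|\le K^{-11}\}$ by at most $K^{O(1)}$. Then its first two derivatives have operator norm at most $K^{O(1)}$ on that ball. We use this repeatedly when composing approximations.

The first lemma says that changing $\ta$ rarely takes a point across an algebraic hypersurface of low degree.

\begin{lemma}\label{LEM:move}
Let $S=\{f\le0\}$, where $f$ is a real polynomial of degree at most $K^c$. If $|t-s|\le K^{-\s_0}$ and $0\le\ta\le K^c$, then
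\[
\PP\big(\ind_S\circ\phi^\ta_{t,s}\ne\ind_S\circ\phi^0_{t,s}\big)\le K^{-c}.
\]
\end{lemma}

\begin{proof}
Lemma \ref{LEM:poly}\,(ii) gives a polynomial $h$ of degree at most $K^{6c}$ with $\|h\|_{L^2}\le1$ and $\|h-\ind_S\|_{L^2}^2\les K^{-2c}$. The polynomial $q(\vartheta)=h(\hat\phi^\vartheta_{t,s}(g))$ has degree at most $B=\lceil K^{7c}\rceil$.

Each $\phi^\vartheta_{t,s}$ preserves $\PP$. Thus, outside an event of probability $O(1/B)$, we have $|h\circ\phi^\vartheta_{t,s}|\le B$ at the $B+1$ Chebyshev nodes of $[0,K^\dl]$. By \eqref{conv1} and \eqref{conv2}, we have $|q|\le2B$ at these nodes. Then \eqref{Markov} gives
\[
|q(\ta)-q(0)|\les B^4K^{c-\dl}=o(1).
\]
On the other hand, outside an event of probability $O(K^{-2c})$, we have $|q(\vartheta)-\ind_S\circ\phi^\vartheta_{t,s}|\le\frac14$ for $\vartheta\in\{0,\ta\}$. The claim follows.
\end{proof}

Given times $t_0<\dots<t_n$, we abbreviate $\Phi_{l,k}=\Phi_{t_l,t_k}$, and similarly for the other flows. Put $x_k=\Phi_{k,0}(g)$. An {\it approximation of $\Phi$} at these times, with error $r$ on an event $G$, is a family of polynomial maps $P_{l,k}$ such that $P_{k,k}=\Id$ and
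\[
|P_{l,k}(x_k)-x_l|\le r\qquad\text{for all }g\in G\text{ and }0\le k,l\le n.
\]
Its degree is the largest degree of the $P_{l,k}$. In the following, $I$ denotes an interval with endpoints in $\TT_{j-1}$, and we always have $n\le K^{2\s_0}$.

The next lemma is the Newton step. Beyond a fixed accuracy, any higher accuracy can be reached at the cost of squaring the degree.

\begin{lemma}\label{LEM:Newton}
There is $A_0=A_0(C_0)$ such that the following holds for each fixed $A$ and all large $j$. Suppose that $\Phi$ has an approximation on $\TT_{j-1}\cap I$, of degree $d\le K^{\s_0}$, with error $K^{-A_0}$ on $G$. Then it has an approximation on $\TT_j\cap I$, of degree $d^2K^{o(1)}$, with error $K^{-A}$ on $G$ minus a negligible event.
\end{lemma}

\begin{proof}
We first work on the coarse grid $\TT_{j-1}\cap I$. Fix an index $i$ and consider $l\ge i$; the case $l\le i$ is symmetric. Write $\hat\phi_k=\hat\phi^0_{k,k-1}$. Define polynomial maps by $y^0_l=P_{l,i}$ and
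\begin{equation}\label{newton}
y^{r+1}_l=y^r_l-\sum_{i<k\le l}(DP_{l,k}\circ P_{k,i})\,\big(y^r_k-\hat\phi_k\circ y^r_{k-1}\big).
\end{equation}
For fixed $r$, their degree is at most $d^2K^{o(1)}$.

Let $g\in G$, and set
\[
J_k=DP_{l,k}(P_{k,i}(x_i)),\qquad w_k=y^r_k(x_i)-x_k,\qquad E_r=\max_{k\ge i}|w_k|.
\]
The polynomial $P_{l,k}\circ\hat\phi_k-P_{l,k-1}$ has size $O(K^{-A_0})$ at $x_{k-1}$. By \eqref{conv2}, its derivative there has size $O(K^{10-A_0})$. Hence
\[
\|J_kD\hat\phi_k(x_{k-1})-J_{k-1}\|_\op\le K^{O(1)-A_0}.
\]
If $E_r\le K^{-A_0}$, Taylor's formula gives
\[
\big|(y^r_k-\hat\phi_k\circ y^r_{k-1})(x_i)-w_k+D\hat\phi_k(x_{k-1})w_{k-1}\big|\le K^{O(1)}E_r^2+K^{-A_*}.
\]
Up to these errors, the sum in \eqref{newton}, evaluated at $x_i$, is
\[
\sum_{i<k\le l}(J_kw_k-J_{k-1}w_{k-1})=w_l,
\]
since $J_l=\Id$ and $w_i=0$. Thus
\[
E_{r+1}\le K^{O(1)-A_0}E_r+K^{O(1)-A_*}.
\]
Choose $A_0\ge11$ so that the factor in front of $E_r$ is at most $K^{-1}$. A bounded number of iterations then gives any fixed polynomial accuracy.

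To pass to $\TT_j\cap I$, compose on both sides with the maps $\hat\phi^0$ to and from the nearest points of the coarse grid. This multiplies the error by $K^{O(1)}$ and the degree by $K^{o(1)}$.
\end{proof}

We next replace the event $G$ by one which, at each time, is essentially described by a single polynomial inequality.

\begin{lemma}\label{LEM:alg}
Let $A$ be large in terms of $C_0$. Let $(P_{l,k})$ be an approximation of $\Phi$ on $\TT_j\cap I$, of degree $d\le K^{3\s_0}$, with error $K^{-A}$ on $G$. Then there are an event $G^*$ and sets $S_i=\{f_i\le0\}$, with $\deg f_i\le d^2K^{o(1)}$, such that the following hold up to negligible events:
\begin{itemize}
\item[(a)] $G\subset G^*$;
\item[(b)] $(P_{l,k})$ has error $K^{O(1)-A}$ on $G^*$;
\item[(c)] $\Phi_{i,0}(G^*)=S_i$ for each $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C_1=C_0+4$. With all indices ranging in $\{0,\dots,n\}$, define
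\[
q_k(x)=\sum_l\Big(K^{-2C_1}|P_{l,k}(x)-x|^2
+K^{2(A-C_1)}\sum_{k'=k\pm1}\big|P_{l,k}(x)-P_{l,k'}(\hat\phi^0_{k',k}(x))\big|^2\Big),
\]
and set
\[
Q(g)=\sum_lq_l(x_l),\qquad Q_i=\sum_lq_l\circ P_{l,i}.
\]
By \eqref{conv1} and \eqref{conv2}, we have $Q\le1$ on $G$.

Conversely, suppose only that $q_k(x_k)\le4$, and let $k'=k\pm1$. Then $P_{l,k'}$ moves the point $\hat\phi^0_{k',k}(x_k)$ by at most $K^{O(1)}$. It is therefore $K^{O(1)}$-Lipschitz near $x_{k'}$, and
\[
|P_{l,k}(x_k)-P_{l,k'}(x_{k'})|\le3K^{C_1-A}.
\]
Suppose now that $q_k(x_k)\le4$ for all $k$ from $i$ to $l$, except possibly $k=l$. By telescoping, $|P_{l,i}(x_i)-x_l|\le K^{C_1+1-A}$. Then \eqref{conv2} gives
\[
q_l(P_{l,i}(x_i))=\big(1+O(K^{-2})\big)q_l(x_l).
\]
By induction on $|l-i|$, this identity holds for all $l$ whenever $Q(g)\le3$ or $Q_i(x_i)\le3$. In either case, $|Q(g)-Q_i(x_i)|\le K^{-1}$.

Choose $\ell\in[1,2]$ such that $\PP(|Q-\ell|\le K^{-1})\le2K^{-1}$. The sets $G^*=\{Q\le\ell\}$ and $S_i=\{Q_i\le\ell\}$ have the required properties.
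\end{proof}

\subsection{Passing to the next scale}

\begin{proposition}\label{PROP:step}
Let $0<\s\le\s_0$, and let $j$ be large depending on $\s$. Suppose that $\Phi^j$ has an approximation on $\TT_{j-1}\cap I$, of degree $K_j^\s$, with error $K_j^{-A_0}$ on $G$. Then $\Phi^{j+1}$ has an approximation on $\TT_j\cap I$, of degree $K_{j+1}^{9\s/10}$, with error $K_{j+1}^{-A_0}$ on an event $G'\subset G$ such that
\[
\PP(G\setminus G')\le K_j^{-c/2}.
\]
If $I=[0,T]$, then \eqref{abs} holds for this $j$ and $G$.
\end{proposition}

\begin{proof}
Let $A=10A_0+C$, with $C$ large in terms of $C_0$. We write $x\approx y$ if $|x-y|\le K^{O(1)-A}$. Apply Lemmas \ref{LEM:Newton} and \ref{LEM:alg}. We obtain $G^*$, the sets $S_i$, and an approximation $(P_{l,k})$ of degree $K^{2\s+o(1)}$.

\smallskip\noindent
{\bf Step 1: one time step.} Define the measure-preserving maps
\[
\Xi_i^\ta=\Phi_{0,i}\circ\phi^\ta_{i,i-1}\circ\Phi_{i-1,0}.
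\]
Then $\Xi^0_i=\Id$ and
\begin{equation}\label{prod}
\Phi^{j+1}_{l,0}=\Phi_{l,0}\circ\Xi^1_l\circ\dots\circ\Xi^1_1 .
\end{equation}
We approximate them by
\[
\hat\Xi^\ta_i=\Id+P_{0,i}\circ\hat\phi^\ta_{i,i-1}\circ P_{i-1,0}-P_{0,i}\circ\hat\phi^0_{i,i-1}\circ P_{i-1,0}.
\]
This is a polynomial map of degree $d_1\le K^{4\s+o(1)}$ in $(\ta,g)$, and $\hat\Xi^0_i=\Id$.

Fix $\ta\in[0,K^c]$. Up to negligible events, $\Xi^\ta_i(g)\in G^*$ if and only if $\phi^\ta_{i,i-1}(x_{i-1})\in S_i$. By Lemma \ref{LEM:move}, outside an event of probability $O(K^{-c})$,
\begin{equation}\label{stay}
g\in G^*\quad\Longrightarrow\quad\Xi_i^\ta(g)\in G^*\ \text{ and }\ \hat\Xi^\ta_i(g)\approx\Xi^\ta_i(g).
\end{equation}
The second conclusion follows from the first and Lemma \ref{LEM:alg}\,(b).

Now let $f$ be a polynomial of degree $O(d_1)$, and let $M>0$. Suppose that $g\in G^*$ and $|f(g)|\le M$. By \eqref{conv2}, the point $\phi^0_{i,i-1}(x_{i-1})$ lies in the set $\{|f\circ P_{0,i}|^2\le4M^2\}$. By Lemma \ref{LEM:move}, so does $\phi^\ta_{i,i-1}(x_{i-1})$, outside an event of probability $K^{-c}$. Using \eqref{conv2} at the point $\Xi^\ta_i(g)$, we obtain
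\begin{equation}\label{stay2}
|f(\hat\Xi^\ta_i(g))|\le4M,\qquad|f(\hat\Xi^\ta_i(g))-f(\Xi^\ta_i(g))|\le MK^{O(1)-A}.
\end{equation}

We impose \eqref{stay} and \eqref{stay2} at $\ta=1$ and at $O(K^{9\s_0})$ Chebyshev nodes of $[0,K^c]$. The exceptional event has probability at most $K^{10\s_0-c}$. Let $[\ta^k]$ denote the coefficient of $\ta^k$, and put $M_0=K^{C_0+3}$. Outside the exceptional event, \eqref{Markov} and \eqref{conv1} show that $g\in G^*$ and $|f(g)|\le M$ imply
\begin{equation}\label{coef}
\big|[\ta^k]f(\hat\Xi_i^\ta(g))\big|\le MK^{-kc/2},\qquad
\big|[\ta^k]\hat\Xi^\ta_i(g)\big|\le M_0K^{-kc/2},\qquad k\ge1 .
\end{equation}
The same statements hold for the inverses $(\Xi^\ta_i)^{-1}=\Phi_{0,i-1}\circ\phi^\ta_{i-1,i}\circ\Phi_{i,0}$, which have the same form.

\smallskip\noindent
{\bf Step 2: truncated compositions.} Let $m_0=\lceil4A/c\rceil$ and fix $l$. For $i\le l$, we define
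\[
F_i^\ta=\Id+\sum_{m=1}^{m_0}\ta^mf_{i,m}
\]
by backward recursion. We set $F^\ta_l=\Id$, and let $F^\ta_{i-1}$ be the Taylor polynomial of order $m_0$ in $\ta$ of $F^\ta_i\circ\hat\Xi^\ta_i$. Explicitly,
\begin{equation}\label{rec}
f_{i-1,m}=f_{i,m}+[\ta^m]\hat\Xi^\ta_i+\sum_{k=1}^{m-1}[\ta^k]\big(f_{i,m-k}\circ\hat\Xi^\ta_i\big).
\end{equation}
Since $\hat\Xi^0_i=\Id$, the coefficient $[\ta^k](f\circ\hat\Xi^\ta_i)$ has degree at most $\deg f+kd_1$. Hence $\deg f_{i,m}\le md_1$, independently of the number of time steps.

Let $M_m=M_0K^{-mc/4}$. Apply Step 1 with $f=f_{i,m}$ and $M=M_m$, for all $l,i,m$. Do the same for $i\ge l$, using the inverse maps. Let $\mathcal B$ be the union of all the exceptional events, so that $\PP(\mathcal B)\les K^{14\s_0-c}$.

Let $g\in G^*\setminus\mathcal B$. We claim that $|f_{i,m}(g)|\le M_m$ for all $i$ and $m$. Indeed, by induction on $m$, summing \eqref{rec} in $i$ and using \eqref{coef},
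\[
|f_{i,m}(g)|\le n\sum_{k=1}^mM_{m-k}K^{-kc/2}=M_m\,n\sum_{k=1}^mK^{-kc/4}\le M_m .
\]
Using \eqref{coef} again to bound the discarded Taylor coefficients, we get
\[
|F^1_i(\hat\Xi^1_i(g))-F^1_{i-1}(g)|\le\sum_{m=0}^{m_0}\sum_{k>m_0-m}M_mK^{-kc/2}\les M_{m_0}\le M_0K^{-A}.
\]
With \eqref{stay} and \eqref{stay2}, this yields
\begin{equation}\label{conj}
F^1_i(\Xi_i^1(g))\approx F^1_{i-1}(g)\qquad\text{for }g\in G^*\setminus\mathcal B .
\end{equation}

\smallskip\noindent
{\bf Step 3: conclusion.} Let $g_0=g$ and $g_i=\Xi^1_i(g_{i-1})$. Define
\[
G'=\{g\in G\cap G^*:\ g_i\notin\mathcal B\text{ for all }i\}.
\]
Each $g_i$ has law $\PP$, so $\PP(G\setminus G')\les K^{16\s_0-c}\ll K^{-c/2}$. On $G'$, all the $g_i$ lie in $G^*$ by \eqref{stay}. Summing \eqref{conj} along the sequence $(g_i)$ gives $F^1_k(g_k)\approx g_l$ for $k\le l$, and likewise for $k\ge l$.

By \eqref{prod}, for $k\ne l$ the polynomial map $P_{l,0}\circ F^1_k\circ P_{0,k}$ approximates $\Phi^{j+1}_{l,k}$ on $G'$. Its error is $K^{O(1)-A}\le K_{j+1}^{-A_0}$, and its degree is $K^{8\s+o(1)}\le K_{j+1}^{9\s/10}$.

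It remains to prove \eqref{abs}. By density, we may assume that $e$ has finitely many nonzero coordinates. Let $f=\jb{e,P_{l,0}}$. On $G^*$, we have $f\approx\jb{e,\Phi_{l,0}}$, which is a standard Gaussian variable. Thus $|f|\le K^{c/8}$ on $G^*$, up to a negligible event. Apply Step 1 to this $f$ for every $l$, and enlarge $\mathcal B$ accordingly. By \eqref{stay2} and \eqref{coef},
\[
|f(g_i)-f(g_{i-1})|\les K^{c/8-c/2}.
\]
Since $f(g_l)-f(g_0)\approx\jb{e,\Phi^{j+1}_{l,0}(g)-\Phi^j_{l,0}(g)}$, summing in $i$ proves \eqref{abs}.
\end{proof}

\subsection{Proof of Theorem \ref{THM:abs}}

Let $j_0$ be large. Let $I$ be one of the $n_0\les K_{j_0}^{\s_0}$ intervals between consecutive points of $\TT_{j_0-1}$. By (H2), the hypothesis of Proposition \ref{PROP:step} holds on $I$ with $j=j_0$, $\s=\s_0$, and an event of probability at least $1-K_{j_0}^{-1}$.

Iterating the proposition, we obtain approximations of $\Phi^j$ on $\TT_{j-1}\cap I$ for all $j\ge j_0$, outside an event of probability $O(K_{j_0}^{-c/2})$. Their degree is $K_j^{o(1)}$. Indeed, once $j$ is large enough, the proposition can be applied with $9\s/10$ in place of $\s$, and this can be repeated.

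We now join the intervals. Keep $j_0$ fixed and take $j_*$ much larger. At level $j_*$, apply Lemma \ref{LEM:Newton} on each interval, with $A$ large in terms of $n_0$ and $C_0$. Then compose the approximations across the intervals. There are at most $n_0$ compositions, and each multiplies the error by $K_{j_*}^{O(1)}$. We obtain an approximation of $\Phi^{j_*}$ on all of $\TT_{j_*-1}$, of degree $K_{j_*}^{o(1)}$ and error $K_{j_*}^{-A_0}$. It holds outside an event of probability $O(K_{j_0}^{\s_0-c/2})$.

Finally, iterate Proposition \ref{PROP:step} with $I=[0,T]$, starting from $j_*$. Let $G$ be the intersection of the resulting events. Then \eqref{abs} holds for all $j\ge j_*$, and $\PP(G)\ge1-\eta$ if $j_0$ was chosen large enough.\qed

\section{Gaussian coordinates for the Gibbs measure}\label{SEC:4}

From now on, $0<\be^2<6\pi$ and $N$ is large. We set
\[
\al=\max\Big(\frac54,\frac{\be^2}{4\pi}\Big)<\frac32,\qquad \dl=\frac13\Big(\frac32-\al\Big).
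\]
Let $\EE_L$ be the space of real trigonometric polynomials with frequencies $\jb n\le L$, equipped with the $L^2$ inner product. We write $\|\cdot\|_r$ for the norm of $L^r(\T^2)$.

\subsection{The effective potential}

Fix a smooth non-increasing function $\chi_0$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For real $L>0$, set
\[
Q_L=\Pi_N\chi_0(\Ld/L),\qquad C_L=Q_L^2\Ld^{-2}.
\]
We usually suppress the dependence on $N$. Note that $Q_L=0$ for $L\le1$, and $Q_L=\Pi_N$ for $L\ge4N$. For $L\le N/2$, the operator $Q_L$ depends on neither $N$ nor $\chi$.

A dot denotes the derivative $L\partial_L$. The operator $\dot C_L$ is non-negative, and its kernel satisfies
\begin{equation}\label{ker1}
|\nabla^k\dot C_L(x)|\les L^k(1+L|x|)^{-10}.
\end{equation}
For $1\le L\le4N$, we have $C_L(0)=\frac1{2\pi}\log L+O(1)$. Combining this with \eqref{ker1}, we obtain
\begin{equation}\label{ker2}
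(C_{L'}-C_L)(x)=\frac1{2\pi}\log_+\frac{\min(L',|x|^{-1})}{L}+O\big((1+L|x|)^{-10}\big)
\end{equation}
for $1\le L\le L'\le4N$. Put
\[
\Gamma_L=e^{\be^2C_L(0)/2}\les L^\al,\qquad V^1_L(\varphi)=-\frac{\lambda\Gamma_L}\be\int_{\T^2}\cos(\be\varphi)\,dx .
\]
The effective potential $V_L$ is defined by
\[
e^{-V_L(\varphi)}=\E\, e^{-V^1_{4N}(\varphi+\zeta)},
\]
where $\zeta$ is centered Gaussian with covariance $C_{4N}-C_L$. It solves Polchinski's equation
\begin{equation}\label{Pol}
L\partial_Le^{-V_L}=-\tfrac12\operatorname{tr}\big(\dot C_LD^2e^{-V_L}\big).
\end{equation}

\begin{lemma}\label{LEM:V}
Let $1\le L\le4N$ and $r\ge1$. For $\varphi,h_1,\dots,h_r\in\EE_L$, we have
\begin{equation}\label{Vbd}
\big|D^r(V_L-V^1_L)(\varphi)[h_1,\dots,h_r]\big|\le C_rL^{2\al-2}\|h_1\|_1\prod_{i=2}^r\|h_i\|_\infty .
\end{equation}
For fixed $L$, the function $DV_L$ converges on $\EE_L$ as $N\to\infty$, locally uniformly with all derivatives. The limit does not depend on $\chi$.
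\end{lemma}

\begin{proof}
We follow \cite{BK,BB}. The Taylor series of $V_L$ in $\lambda$ has the form
\begin{equation}\label{Mayer}
\sum_{k\ge1}\frac1{k!}\int v^k_L(z_1,\dots,z_k)\,e^{i\be\sum_a\s_a\varphi(x_a)}\,dz_1\cdots dz_k,
\end{equation}
where $z_a=(\s_a,x_a)\in\{\pm1\}\times\T^2$ and the kernels are symmetric and translation invariant. Let $W_L=\frac{\be^2}2\sum_{a,b}\s_a\s_bC_L(x_a-x_b)$. By \eqref{Pol}, we have $v_L^1=-\lambda\Gamma_L/2\be$ and, for $k\ge2$,
\begin{equation}\label{Duh}
v^k_L=\frac{\be^2}2\int_L^{4N}e^{-(W_{L'}-W_L)}\sum_{I,J}v^{|I|}_{L'}(z_I)v^{|J|}_{L'}(z_J)
\sum_{a\in I,\,b\in J}\s_a\s_b\dot C_{L'}(x_a-x_b)\frac{dL'}{L'}.
\end{equation}
Here $(I,J)$ runs over the ordered partitions of $\{1,\dots,k\}$ into two nonempty sets. In particular,
\[
v^2_L=(v_L^1)^2\big(1-e^{-\be^2\s_1\s_2(C_{4N}-C_L)(x_1-x_2)}\big).
\]

Give a configuration the weight $\varpi_L=L|x_1-x_2|$ if it is a neutral pair (that is, $k=2$ and $\s_1=-\s_2$), and the weight $\varpi_L=k$ otherwise. Let $n_k(L)=\frac1{k!}\int|v^k_L|\varpi_L\,dz$. We claim that
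\begin{equation}\label{nk}
n_k(L)\le c_kL^{2-k(2-\al)}\qquad\text{with }c_k\le C^k.
\end{equation}
This is clear for $k=1$. For $k=2$, put $y=L|x_1-x_2|$. By \eqref{ker2}, we have $|v^2_L|\les L^{2\al}(1+y)^{-10}$ for equal charges, and $|v^2_L|\les L^{2\al}y^{-2\al}(1+y)^{-7}$ for a neutral pair. Since $2\al<3$, the weight makes the singularity integrable, and \eqref{nk} follows.

Let $k\ge3$. Integrating over the relative translation of the two clusters gives
\[
\int_{\T^2}\Big|\sum_{a\in I,\,b\in J}\s_a\s_b\dot C_L(x_a-x_b+y)\Big|dy\les L^{-2}\varpi_L(z_I)\varpi_L(z_J).
\]
Indeed, each neutral pair produces a finite difference of $\dot C_L$, which we estimate by \eqref{ker1}. Hence
\[
n_k(L)\le Ck\int_L^{4N}\big\|e^{-(W_{L'}-W_L)}\big\|_{L^\infty}(L')^{-2}\sum_{a+b=k}n_a(L')n_b(L')\frac{dL'}{L'} .
\]
We always have $W_{L'}\ge W_L$. For $k\ge4$ we have $k(2-\al)-2\gtrsim k$, so we may take $c_k=C\sum_{a+b=k}c_ac_b$. This Catalan recursion gives exponential growth.

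For $k=3$, we may assume that $\s_1=\s_2$. Write $q_{ab}=(C_{L'}-C_L)(x_a-x_b)$. By \eqref{ker2} and the triangle inequality,
\[
-C\le q_{ab}\le q_{11},\qquad q_{12}\ge\min(q_{13},q_{23})-C.
\]
Thus $\sum_{a,b}\s_a\s_bq_{ab}\ge q_{11}-C$, and $e^{-(W_{L'}-W_L)}\les(L/L')^{\be^2/4\pi}$. Since $3\al-4<\be^2/4\pi$, the integral is $O(L^{3\al-4})$. This proves \eqref{nk}.

For fixed $N$ and $\varphi$, the function $V_L(\varphi)$ is real analytic in $\lambda\in\R$. By \eqref{nk}, it therefore equals \eqref{Mayer} when $L\ge L_0$, where $L_0$ is large and independent of $N$. Differentiate the $k$-th term. By translation invariance, and the mean value theorem for a neutral pair, its $r$-th derivative is bounded by
\[
C_rk^{r-1}n_k(L)\big(\|h_1\|_1+L^{-1}\|\nabla h_1\|_1\big)\prod_{i\ge2}\|h_i\|_\infty .
\]
Summing over $k\ge2$ and using Bernstein's inequality, we obtain \eqref{Vbd} for $L\ge L_0$.

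As $N\to\infty$, each $v^k_L$ converges in the weighted $L^1$ norm to a limit independent of $\chi$. This follows by dominated convergence, from the explicit formula for $k=2$ and then inductively from \eqref{Duh}. Hence the derivatives of $V_L$ converge.

Finally, for $L<L_0$, write $e^{-V_L(\varphi)}=\E\, e^{-V_{L_0}(\varphi+\zeta)}$, where $\zeta\in\EE_{L_0}$ has covariance $C_{L_0}-C_L$. The derivatives of $V_L$ are sums of joint cumulants of derivatives of $V_{L_0}$ under a tilted probability measure, and so are bounded. They converge by dominated convergence, since the $V_{L_0}$ are uniformly Lipschitz on $\EE_{L_0}$.
\end{proof}

\subsection{The transport map}

We identify $DV_L$ with its $L^2$ gradient, and define
\[
Y_L(u)=-\Ld^{-2}\dot Q_L\,DV_L(Q_Lu).
\]
This vector field takes values in $\EE_L$, depends only on the projection of $u$ onto $\EE_L$, and vanishes for $L\ge4N$. The kernels of $Q_L$ and $L^{-s}\Ld^s\dot Q_L$ are bounded in $L^1$. Thus Lemma \ref{LEM:V} gives
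\begin{equation}\label{Y1}
\|D^rY_L(u)[h_1,\dots,h_r]\|_\infty\le C_rL^{\al-2}\prod_i\|h_i\|_\infty,\qquad r\ge0 .
\end{equation}
The Hessian in \eqref{Vbd} is symmetric, so we may interpolate between $L^1$ and $L^\infty$. This gives
\begin{equation}\label{Y2}
-\Ld\, DY_L(u)=\lambda\be\,\Ld^{-1}\dot Q_L\,\Gamma_L\cos(\be Q_Lu)\,Q_L+O(L^{2\al-3})
\end{equation}
in the operator norm on $L^2$, where the cosine acts by multiplication. In particular, $\|\Ld DY_L\|_\op\les L^{\al-1}$ and $\|DY_L\|_\op\les L^{\al-2}$.

Let $U_L$ be the solution of $\dot U_L=Y_L\circ U_L$ with $U_L=\Id$ for $L\le1$. It is a diffeomorphism of $\EE_L$, extended by the identity on the remaining modes.

\begin{lemma}\label{LEM:U}
\textup{(i)} The map $U_L$ sends $\mu_1$ to $Z_N^{-1}e^{-V_L(Q_Lu)}d\mu_1(u)$. In particular, $U_{4N}$ sends $\mu_1$ to $\rho_N$.

\noindent\textup{(ii)} For $1\le L\le L'$, we have $\sup_\psi\|U_{L'}(\psi)-U_L(\psi)\|_\infty\les L^{\al-2}$.

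\noindent\textup{(iii)} Let $\eps>0$. There is a homeomorphism $U$ of $H^{-\eps}$, independent of $\chi$, such that $U_{4N}\to U$ and $U_{4N}^{-1}\to U^{-1}$ locally uniformly as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $G=e^{-V_L}$ and $f(u)=G(Q_Lu)$. On $\EE_{4N}$, the divergence with respect to $\mu_1$ is $\operatorname{div}_{\mu_1}X=\operatorname{div}X-\jb{\Ld^2u,X}$. By \eqref{Pol},
\[
\operatorname{div}_{\mu_1}(fY_L)=\tfrac12\operatorname{tr}\big(\dot C_LD^2G(Q_Lu)\big)-\jb{\dot Q_Lu,DG(Q_Lu)}=-\dot f .
\]
Since $f\equiv Z_N$ at $L=1$, this continuity equation proves (i). Part (ii) follows from \eqref{Y1}.

For fixed $L$, the maps $U_L^{\pm1}$ converge as $N\to\infty$, by Lemma \ref{LEM:V}. By \eqref{Y1} and Gronwall's inequality, they are uniformly Lipschitz with respect to $L^\infty$ perturbations. The forward and backward flows of $Y$ between $L$ and any $L'\ge L$ move points by $O(L^{\al-2})$ in $L^\infty$. Letting $L\to\infty$ proves (iii).
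\end{proof}

Set
\[
M_L(\psi)=DU_L(\psi)^{-1},\qquad m_L=\Ld(M_L-\Id).
\]
The operator $m_L(\psi)$ acts on $\EE_L$ and vanishes on its orthogonal complement. It satisfies
\[
\dot m_L=-\Ld\,DY_L(U_L\psi)-m_L\,DY_L(U_L\psi),\qquad m_1=0.
\]
Gronwall's inequality gives $\|m_L\|_\op\les L^{\al-1}$. Inserting this bound and \eqref{Y2}, we obtain
\begin{equation}\label{m1}
\dot m_L(\psi)=\lambda\be\,\Ld^{-1}\dot Q_L\,\Gamma_L\cos(\be Q_LU_L\psi)\,Q_L+O(L^{2\al-3})
\end{equation}
in operator norm, uniformly in $\psi$.

By \eqref{Y1}, all derivatives of $M_L$ are uniformly bounded as multilinear maps on $L^\infty$. Since $\dim\EE_L\les L^2$, we get the Hilbert--Schmidt bound
\begin{equation}\label{m2}
\big|D^rm_L(\psi)[h_1,\dots,h_r]\big|\le C_rL^2\prod_i\|h_i\|_\infty,\qquad h_i\in\EE_L,\quad r\ge0 .
\end{equation}

\subsection{The equation in the new coordinates}

Let $E=L^2(\T^2)\times L^2(\T^2)$, and let $X=(w,p)$ denote a pair of distributions. Define
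\[
S(t)=\exp\left(t\begin{pmatrix}0&\Ld\\-\Ld&-\kappa\end{pmatrix}\right),\qquad
\mathbf a_L(X)=\begin{pmatrix}0&-m_L\\ m_L^{\mathsf T}&0\end{pmatrix},
\]
where $m_L$ is evaluated at $\psi=\Ld^{-1}w$. In orthonormal coordinates on $\EE_L$, let $(\operatorname{div}m_L)_k=\sum_i\partial_{w_i}(m_L)_{ik}$, and set
\[
\mathbf b_L(X)=\big(m_Lp,\ -m_L^{\mathsf T}w+\operatorname{div}m_L\big).
\]
This is a smooth vector field on $\EE_L\times\EE_L$ with at most linear growth. Since $\mathbf a_L$ is skew-symmetric, the second derivatives of $f$ cancel in $D^*(\mathbf a_LDf)$, and we find
\begin{equation}\label{ab}
\mathbf b_L\cdot Df=D^*(\mathbf a_LDf).
\end{equation}
In particular, the flow of $\mathbf b_L$ preserves the standard Gaussian measure.

\begin{lemma}\label{LEM:eq}
Let $L=4N$. Under the substitution $u_N=U_L(\Ld^{-1}w)$ and $\dt u_N=p$, equation \eqref{SGN} becomes
\begin{equation}\label{X}
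X(t)=X^{\mathrm{lin}}(t)+\int_0^tS(t-s)\,\mathbf b_L(X(s))\,ds,
\end{equation}
where
\[
X^{\mathrm{lin}}(t)=S(t)X(0)+\sqrt{2\kappa}\int_0^tS(t-s)(0,\xi(ds)).
\]
\end{lemma}

\begin{proof}
It suffices to work on $\EE_L$, where $u=u_N$ is $C^1$ in time. By the chain rule, $\dt w=\Ld M_Lp=\Ld p+m_Lp$. Lemma \ref{LEM:U}\,(i) and the change of variables formula give
\[
\tfrac12|\Ld u|^2+V_L(Q_Lu)=\tfrac12|\Ld\psi|^2+\log\det DU_L(\psi)+\text{const},\qquad u=U_L(\psi).
\]
Taking the gradient in $u$, we get
\[
\Ld^2u+\lambda\gamma_N\Pi_N\sin(\be\Pi_Nu)=M_L^{\mathsf T}\big(\Ld w+D_\psi\log\det DU_L\big).
\]
By the Piola identity $\sum_i\partial_{\psi_i}\big(\det DU_L\,(M_L)_{ik}\big)=0$, the right-hand side equals
\[
\Ld w+m_L^{\mathsf T}w-\operatorname{div}m_L.
\]
This gives the equation for $p$.
\end{proof}

We will study \eqref{X} for all $L\ge1$, with $X(0)$ a white noise independent of $\xi$. For $L\ge4N$, it is equivalent to \eqref{SGN} with data of law $\vec\rho_N$.

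\section{Short-time expansion of the dynamics}\label{SEC:5}

\subsection{The interaction picture}

Let $H=E\oplus L^2(\R_+\times\T^2)$ and $g=(X(0),\xi)$. We can write $X^{\mathrm{lin}}(t)=\iota_t^*g$, with operators $\iota_t:E\to H$. The linear process is stationary with white noise marginals, so that
\begin{equation}\label{iota}
\iota_t^*\iota_s=S(t-s),\qquad t\ge s.
\end{equation}
In particular, each $\iota_t$ is an isometry. We work on a set of full measure, invariant under translations by $H$, on which each mode of $\iota_t^*g$ is continuous in $t$ and $\iota_t^*(g+h)=\iota_t^*g+\iota_t^*h$ for $h\in H$. Define
\[
a_L(t,g)=\iota_t\,\mathbf a_L(\iota_t^*g)\,\iota_t^*,\qquad b_L(t,g)=\iota_t\,\mathbf b_L(\iota_t^*g).
\]
By \eqref{ab}, the pair $(a_L(t),b_L(t))$ satisfies \eqref{form} on $\Omega$. If $\dt g(t)=b_L(t,g(t))$ and $g(0)=g$, then \eqref{iota} shows that $X(t)=\iota_t^*g(t)$ solves \eqref{X}. Moreover,
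\begin{equation}\label{Xg}
X(t)-X^{\mathrm{lin}}(t)=S(t-T)\,\iota_T^*(g(t)-g),\qquad0\le t\le T.
\end{equation}

Let $\Psi(t)=\Ld^{-1}w^{\mathrm{lin}}(t)$ be the stationary linear wave. Its $n$-th Fourier mode has covariance $\jb n^{-2}r_n(t-t')$, where $|r_n|\le1$. For $\jb n>\kappa$, with $\omega_n^2=\jb n^2-\kappa^2/4$, we have
\begin{equation}\label{rn}
r_n(s)=e^{-\kappa|s|/2}\Big(\cos(s\omega_n)+\frac{\kappa}{2\omega_n}\sin(|s|\omega_n)\Big).
\end{equation}

\subsection{A random operator estimate}

The next lemma is the only place where dispersion is used. It gains a factor $(L|J|)^{-1/2}$ over the trivial bound $|J|L^\al$.

\begin{lemma}\label{LEM:op}
Let $1<L\le4N$, and let $J\subset\R_+$ be an interval with $|J|\le1$. Let $A(t):L^2\to H$ and $B(t):H\to L^2$ be continuous deterministic families of operators, of norm $O(1)$ and rank $O(L^2)$. For a random function $F(t,x)$, acting by multiplication, set
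\[
\nn F=\bigg\|\,\Big\|\int_JA(t)F(t)B(t)\,dt\Big\|_\op\bigg\|_{L^p(\Omega)} .
\]
Then, for all finite $p$ and all $\eps>0$,
\[
\nn{\Gamma_Le^{i\be Q_LU_L\Psi}}\les|J|^{1/2}L^{\al-1/2+\eps}.
\]
\end{lemma}

\begin{proof}
We may take $p$ large in terms of $\eps$. Below, $M$ and $M_1,\dots,M_7$ range over the numbers $L,L/2,L/4,\dots$ that exceed $1$.

Enlarging the probability space and splitting each Fourier mode separately, we write $Q_L\Psi=\sum_M\Psi_M$. Here the $\Psi_M$ are independent stationary Gaussian fields with covariances
\[
c_M(s,y)=\frac1{4\pi^2}\sum_n\frac{(Q_M^2-Q_{M/2}^2)(n)}{\jb n^2}\,r_n(s)\,e^{in\cdot y}.
\]
The sum is supported on $M/4<\jb n<M$. For $|s|\le1$, we have
\begin{equation}\label{disp}
\|c_M(s)\|_2\les M^{-1},\qquad\|c_M(s)\|_\infty\les(1+M|s|)^{-1/2}.
\end{equation}
The second bound is the standard dispersive estimate. Indeed, by \eqref{rn}, for large $|n|$ the function $r_n(s)$ is a sum of the phases $e^{\pm is|n|}$ times symbols of order zero, uniformly in $|s|\le1$. Poisson summation and stationary phase then apply.

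Let
\[
\Theta_M=\Gamma_M\exp\Big(i\be\sum_{M'\le M}\Psi_{M'}\Big),
\]
with $\Theta_M=1$ for $M\le1$. This is a martingale in $M$, and $|\Theta_M|\les M^\al$.

\smallskip\noindent
{\bf Step 1: products of seven independent fields.} Let $M_1\ge\dots\ge M_7$, and let $\Psi^{(i)}_{M_i}$ be independent copies of the $\Psi_{M_i}$. We claim that, for deterministic $F$,
\begin{equation}\label{seven}
\nn{F\Psi^{(1)}_{M_1}\cdots\Psi^{(7)}_{M_7}}\les L^\eps|J|^{1/2}M_7^{-1/2}\|F\|_{L^\infty}.
\end{equation}
Write $\Psi^{(i)}_{M_i}(t,x)=\jb{k_i(t,x),g_i}$. For $S\subset\{1,\dots,7\}$, put $k_S=\bigotimes_{i\in S}k_i$. In Lemma \ref{LEM:NCK}\,(ii), the operator $h_S$ factors through $L^2(J\times\T^2)$ as $h_S=\mathsf A_SF\,\mathsf B_{S^c}^*$, where
\[
\mathsf A_Sf=\int_J(A(t)\otimes\Id)\big(f(t,\cdot)k_S(t,\cdot)\big)dt,
\]
and $\mathsf B_S$ is defined in the same way with $B(t)^*$ in place of $A(t)$.

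Let $c_S=\prod_{i\in S}c_{M_i}$, and expand $c_S(s,y)=\sum_n\hat c_S(s,n)e^{in\cdot y}$. Then
\[
|\mathsf A_Sf|^2=\sum_n\iint_{J\times J}\hat c_S(t-t',n)\big\langle A(t)(e^{in\cdot x}f(t)),A(t')(e^{in\cdot x}f(t'))\big\rangle\,dt\,dt'.
\]
By Young's inequality in time,
\[
\|\mathsf A_S\|_\op^2+\|\mathsf B_S\|_\op^2\les\int_{|s|\le|J|}\sum_n|\hat c_S(s,n)|\,ds .
\]
If $S\ne\emptyset$, let $M$ be the largest of the $M_i$ with $i\in S$. We apply Cauchy--Schwarz in $n$ and then \eqref{disp}, with the factor of highest frequency in $L^2$ and the others in $L^\infty$. This gives
\[
\sum_n|\hat c_S(s,n)|\les M\|c_S(s)\|_2\les(1+M_7|s|)^{-(|S|-1)/2}.
\]
Thus the norms of $\mathsf A_S$ and $\mathsf B_S$ are $O(|J|^{1/2})$ for every $S$, and $O(M_7^{-1/2})$ if $|S|\ge4$. One of $S$ and $S^c$ has at least four elements, so
\[
\|h_S\|_\op\les|J|^{1/2}M_7^{-1/2}\|F\|_{L^\infty}.
\]
The rank assumption gives $|h|\les L|J|\|F\|_{L^\infty}$. Since $p$ is large, \eqref{seven} follows.

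\smallskip\noindent
{\bf Step 2: the Gaussian exponential.} Let $M_0$ be one of the scales, or $M_0=1$. Let $F$ be a random function with $|F|\le1$, such that $(\Psi_M)_{M>M_0}$ is independent of $(F,(\Psi_M)_{M\le M_0})$. We claim that
\begin{equation}\label{FTheta}
\nn{F\Theta_L}\les L^\eps\big(|J|M_0^\al+|J|^{1/2}L^{\al-1/2}\big).
\end{equation}
Let $R$ be any product of further independent copies of the fields $\Psi_M$. Apply Lemma \ref{LEM:NCK}\,(i) to each martingale increment $\Theta_{M'}-\Theta_{M'/2}$, as a function of $\Psi_{M'}$ with all other variables fixed. For $M\ge M_0$, we obtain
\[
\nn{F\Theta_MR}\le\nn{F\Theta_{M_0}R}+C\sum_{M_0<M'\le M}\nn{F\Theta_{M'}\Psi'_{M'}R},
\]
where $\Psi'_{M'}$ is a new independent copy.

Iterating seven times produces $O(\log^7(2L))$ terms. Those containing $\Theta_{M_0}$ are $O(L^\eps|J|M_0^\al)$ by the triangle inequality, since $\|\Psi_M(t)\|_{L^p(\Omega;L^\infty)}\les L^{\eps}$ for every $\eps>0$. The others have the form
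\[
\nn{F\Theta_{M_7}\Psi^{(1)}_{M_1}\cdots\Psi^{(7)}_{M_7}}.
\]
Conditioning on $F\Theta_{M_7}$ and using \eqref{seven}, we bound them by $L^\eps|J|^{1/2}M_7^{\al-1/2}$. This proves \eqref{FTheta}.

\smallskip\noindent
{\bf Step 3: the transport.} Write
\[
e^{i\be Q_L(U_L\Psi-\Psi)}=1+\sum_MF_M,\qquad
F_M=e^{i\be Q_L(U_M\Psi-\Psi)}-e^{i\be Q_L(U_{M/2}\Psi-\Psi)} .
\]
By Lemma \ref{LEM:U}\,(ii), we have $|F_M|\les M^{\al-2}$. Moreover, $F_M$ depends only on the modes $\jb n\le M$ of $\Psi$. Hence \eqref{FTheta} applies to it with $M_0=\min(2M,L)$. Including the constant term, we get
\[
\nn{\Gamma_Le^{i\be Q_LU_L\Psi}}\les L^\eps\sum_M\big(|J|M^{2\al-2}+M^{\al-2}|J|^{1/2}L^{\al-1/2}\big).
\]
Since $2\al-2<\al-\frac12$, the lemma follows.
\end{proof}

\begin{proposition}\label{PROP:avg}
For $1\le L\le L'$, $|J|\le1$, and finite $p$, we have
\[
\bigg\|\,\Big\|\int_J\big(a_{L'}(t)-a_L(t)\big)dt\Big\|_\op\bigg\|_{L^p(\Omega)}\les L^{-\dl}|J|^{1/2+\dl}.
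\]
\end{proposition}

\begin{proof}
Let $\iota_t^w$ and $\iota^p_t$ be the restrictions of $\iota_t$ to the two factors of $E$. Then $a_L(t)$ is the difference between $\iota^p_tm_L(\Psi(t))^{\mathsf T}(\iota^w_t)^*$ and its transpose.

We estimate $\int_J\dot a_L\,dt$ using \eqref{m1}. The remainder contributes $O(|J|L^{2\al-3})=O(|J|L^{-6\dl})$. To the main term we apply Lemma \ref{LEM:op}, with
\[
A(t)=L\,\iota_t^w\Ld^{-1}\dot Q_L,\qquad B(t)=Q_L(\iota^p_t)^*.
\]
Interpolating with the trivial bound, we see that it contributes at most a constant times
\[
\big(|J|^{1/2}L^{\al-3/2+\dl}\big)^{1-2\dl}\big(|J|L^{\al-1}\big)^{2\dl}\le|J|^{1/2+\dl}L^{-\dl}.
\]
It remains to integrate with respect to $dL/L$.
\end{proof}

\subsection{The Dyson series}

Let $K=K_j$ and $0\le\ta\le K^\dl$. Set
\[
a=a_K+\ta(a_{K^{10}}-a_K),\qquad b=b_K+\ta(b_{K^{10}}-b_K).
\]
Let $\phi^\ta_{t,s}$ be the solution map of $\dt g(t)=b(t,g(t))$. It is globally defined, since $b$ is locally Lipschitz along $H$ and grows at most linearly.

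This map preserves $\PP$. Indeed, if we replace $\iota_t$ by a step function of $t$, we obtain a composition of finite-dimensional flows, each of which preserves the Gaussian measure by \eqref{ab}. These compositions converge pathwise to $\phi^\ta_{t,s}$ as the mesh tends to zero. Thus $\phi^\ta$ is a flow in the sense of Section \ref{SEC:3}. We let $\Phi^j$ be the flow of $b_{K_j}$.

\begin{proposition}\label{PROP:short}
The flows $\phi^\ta$ satisfy \textup{(H1)} and \textup{(H2)}, uniformly in $N$. Moreover, for unit vectors $e\in H$, finite $p$, and $\eps>0$,
\begin{equation}\label{Holder}
\big\|\jb{e,\phi^\ta_{t,s}-\Id}\big\|_{L^p(\Omega)}\les K^\eps|t-s|^{1/2},\qquad s,t\in[0,T].
\end{equation}
\end{proposition}

\begin{proof}
The Hilbert--Schmidt norm of $D^ra$ is the $L^2$ norm of its value on $r$ independent Gaussian directions. The projection of $\Psi(t)$ onto $\EE_L$ has norm $O(\log(2L))$ in $L^2(\Omega;L^\infty)$. Hence \eqref{m2} gives
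\[
|D^ra|\le C_rK^{21}(\log K)^r.
\]
Thus $a$ is tame, and so is $b$ by \eqref{form}. Fix $C_1$ such that $b\prec K^{C_1}$. By measure preservation, this proves (H1).

Let $\nu=\frac12+\dl$ and $\A_r=b(r)\cdot D$. We let $\A_r$ act componentwise on Hilbert space valued functions. For an interval $J$, put
\[
\A_Jh=\int_J\A_rh\,dr=D^*\Big(\int_Ja(r)\,dr\;Dh\Big).
\]
Recall that $a_1=0$ and $\ta\le K^\dl$. By Proposition \ref{PROP:avg}, the operator norm of $|J|^{-\nu}\int_Ja\,dr$ is bounded in every $L^p$. Lemma \ref{LEM:tame} therefore gives
\begin{equation}\label{key}
h\prec K^s\quad\Longrightarrow\quad|J|^{-\nu}\A_Jh\prec K^s,
\end{equation}
uniformly in $|J|\le1$.

Fix $\eps>0$ and let $\tau=K^{-\eps}$. Suppose that $0\le t-s\le\tau$; the other time direction is symmetric. For $r\in[s,t]$, define the $H$-valued functions
\[
f_1(r)=\int_r^tb(r')\,dr',\qquad f_{m+1}(r)=\int_r^t\A_{r'}f_m(r')\,dr' .
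\]
For each fixed $m$, both $f_m$ and $\partial_rf_m$ are tame. Differentiating $g(r)+\sum_{m\le m_0}f_m(r,g(r))$ along a trajectory, we find
\begin{equation}\label{Dyson}
\phi^\ta_{t,s}=\Id+\sum_{m=1}^{m_0}f_m(s)+\int_s^t\big(\A_rf_{m_0}(r)\big)\circ\phi^\ta_{r,s}\,dr .
\end{equation}

We claim that
\begin{equation}\label{ind}
|r-r'|^{-\nu}\big(f_m(r)-f_m(r')\big)\prec K^{C_1}\tau^{(m-1)\nu}.
\end{equation}
Since $f_m(t)=0$, this implies that $f_m\prec K^{C_1}\tau^{m\nu}$. The claim is clear for $m=1$. Suppose that it holds for $m$, and let $J=[r,r']$. Dyadic Riemann sums give
\[
\int_J\A_\varrho f_m(\varrho)\,d\varrho=\A_Jf_m(r)+\sum_{k\ge1}\sum_{J'}\A_{J'}\big(f_m(r_{J'})-f_m(r_{J'}-|J'|)\big).
\]
Here $J'$ runs over the $2^{k-1}$ right halves created at the $k$-th bisection of $J$, and $r_{J'}$ is the left endpoint of $J'$. By \eqref{key}, for any $\eps'>0$ the $L^p$ norm of the right-hand side is at most a constant times
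\[
K^{C_1+\eps'}\tau^{(m-1)\nu}\Big(|J|^\nu\tau^\nu+\sum_{k\ge1}2^k(2^{-k}|J|)^{2\nu}\Big)\les K^{C_1+\eps'}\tau^{m\nu}|J|^\nu .
\]
We used $2\nu>1$. This proves \eqref{ind}.

By Lemma \ref{LEM:tame} and measure preservation, the last term of \eqref{Dyson} has $L^p$ norm
\[
O\big(|t-s|K^{2C_1+1}\tau^{m_0\nu}\big).
\]
Given $A$, this is $O(|t-s|K^{-A-1})$ for a suitable $m_0=m_0(\eps,A)$.

The sum in \eqref{Dyson} is a polynomial of degree at most $m_0$ in $\ta$, with tame coefficients. Truncating the chaos expansion of a tame function at order $K^{\eps/2}$ causes an $L^2$ error $O(K^{C-k\eps/4})$, for every $k$. Polynomials in finitely many coordinates, with values in coordinate subspaces, are dense in each finite sum of chaoses. This proves (H2).

Finally, $\jb{e,f_1(r)-f_1(r')}=D^*\big(\int_Ja\,d\varrho\;e\big)$. Hence \eqref{ind} holds for $\jb{e,f_1}$ with $C_1$ replaced by $0$. By the same induction, this is also true of every $\jb{e,f_m}$. Then \eqref{Dyson} gives \eqref{Holder} for $|t-s|\le\tau$. The general case follows by subdividing the time interval, since $\eps$ is arbitrary.
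\end{proof}

\section{Proof of Theorem \ref{THM:main}}\label{SEC:6}

Fix $T\in\N$ and $\eps>0$, and let $\mathcal X=C([0,T];H^{-1-\eps}\times H^{-1-\eps})$. Almost surely, $X^{\mathrm{lin}}\in\mathcal X$. Let $X^{N,j}$ be the solution of \eqref{X} with $L=K_j$, and let $X^N$ be the solution with $L=4N$. Thus $X^{N,j}=X^N$ once $K_j\ge4N$.

\smallskip\noindent
{\bf Step 1: approximation uniformly in $N$.} We show that
\begin{equation}\label{unif}
\lim_{j\to\infty}\sup_N\E\big[1\wedge\|X^N-X^{N,j}\|_{\mathcal X}\big]=0 .
\end{equation}
Let $\eta>0$. By Proposition \ref{PROP:short}, Theorem \ref{THM:abs} applies. It gives an event $G$, depending on $N$, and an index $j_*$, which does not.

For a unit vector $e\in H$, let $\Delta_e(t)=\jb{e,\Phi^{j+1}_{t,0}-\Phi^j_{t,0}}$. By \eqref{Holder} and Kolmogorov's criterion, the $C^{1/4}([0,T])$ norm of $\Delta_e$ is $O(K_j^{\eps'})$ in $L^4(\Omega)$, for every $\eps'>0$. We combine this with \eqref{abs}, recalling that $\TT_j$ has mesh at most $K_j^{-\s_0}$. For $j\ge j_*$ and small $\eps'$, we obtain
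\[
\E\Big[\ind_G\sup_{t\le T}|\Delta_e(t)|^2\Big]\les K_j^{-c/2}+K_j^{2\eps'}\big(K_j^{-\s_0/2}+K_j^{-c/4}\big)\les K_j^{-\s_0/4},
\]
uniformly in $e$.

Apply this to the images under $\iota_T$ of the real Fourier basis of $E$. The operators $S(t-T)$ act mode by mode and are uniformly bounded, and $\sum_n\jb n^{-2-2\eps}<\infty$. Thus \eqref{Xg} gives
\[
\E\big[\ind_G\|X^{N,j+1}-X^{N,j}\|_{\mathcal X}^2\big]\les K_j^{-\s_0/4}.
\]
Summing in $j$, we bound the expectation in \eqref{unif} by $\eta+CK_j^{-\s_0/8}$ for $j\ge j_*$. This proves \eqref{unif}.

\smallskip\noindent
{\bf Step 2: the solution map.} Fix $j$. By Lemma \ref{LEM:V}, the vector field $\mathbf b_{K_j}$ converges as $N\to\infty$, locally uniformly with its derivatives. It acts on a fixed finite-dimensional space and has uniformly linear growth. Hence $X^{N,j}$ converges in $\mathcal X$ to the solution $X^{\infty,j}$ of the limiting equation. This remains true if $X^{\mathrm{lin}}$ is replaced by a sequence converging to it in $\mathcal X$.

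By \eqref{unif}, the sequence $X^{\infty,j}$ is Cauchy in probability. Its limit $(w,p)$ is an adapted measurable function of $(X(0),\xi)$, and the limits for different $T$ are consistent. Define
\[
\vec\rho=(U_\#\mu_1)\otimes\mu_0,\qquad\mathcal S(\vec u_0,\xi)=\big(U(\Ld^{-1}w),\,p\big),
\]
where $X(0)=(\Ld U^{-1}(u_0),u_1)$ for $\vec u_0=(u_0,u_1)$. Neither $U$ nor the limiting vector fields depend on $\chi$. This proves (iii).

\smallskip\noindent
{\bf Step 3: convergence.} Let $(\psi,u_1)$ have law $\mu_1\otimes\mu_0$. By Lemma \ref{LEM:U}, the data $(U_{4N}(\psi),u_1)$ have law $\vec\rho_N$ and converge to $(U(\psi),u_1)$. So sequences as in (i) exist, and $\vec\rho_N\to\vec\rho$ weakly.

Now let $\vec u_{0,N}=(u_{0,N},u_{1,N})$ be any such sequence, and set
\[
X_N(0)=\big(\Ld U_{4N}^{-1}(u_{0,N}),u_{1,N}\big).
\]
Each $X_N(0)$ is a white noise independent of $\xi$. The expectation in \eqref{unif} depends only on the joint law of the data and the noise, so \eqref{unif} holds for these data. By Lemma \ref{LEM:U}\,(iii), we have $X_N(0)\to X(0)$ in probability. Step 2 then shows that $X^{N,j}\to X^{\infty,j}$ in probability for each $j$. Hence $X^N\to(w,p)$ in probability in $\mathcal X$.

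By Lemmas \ref{LEM:eq} and \ref{LEM:U}\,(iii), we conclude that $\vec u_N\to\mathcal S(\vec u_0,\xi)$ in probability in $C([0,T];\HH^{-\eps})$. This proves (i).

\smallskip\noindent
{\bf Step 4: invariance and flow property.} For each $t\ge0$, the random variable $\vec u_N(t)$ has law $\vec\rho_N$. Hence $\vec u(t)$ has law $\vec\rho$. The sequence $(\vec u_N(t))_N$ is independent of the future noise $\xi(t+\cdot)$ and converges in probability to $\vec u(t)$. Applying (i) to these data gives
\[
\vec u(t+\cdot)=\mathcal S\big(\vec u(t),\xi(t+\cdot)\big)
\]
almost surely. This proves (ii) and completes the proof of Theorem \ref{THM:main}.\qed

\end{document}
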